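\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pol}{\mathcal{P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Sparse formulas for Sobolev trace norms:\\ Stabilized greedy selection \& bounded depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How large must the Sobolev norm of a function be if it takes prescribed values at $N$ arbitrary points of $\R^d$? For the spaces $L^{m,p}(\R^d)$ with $p>d$, Fefferman, Israel and Luli expressed the answer, up to constants, through $O(N)$ linear functionals of the data. Their functionals may involve arbitrarily many data values. Shvartsman showed that boundedly many values suffice when $m=d=2$.

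We prove that boundedly many values suffice for all $m$ and $d$. The main tool is a stabilized greedy algorithm from kernel approximation. It selects many small, well conditioned subsystems of a linear system, and we use its freedom of choice to spread them evenly over the equations.

We also construct random extension operators of bounded depth. Finally we show that the functionals cannot be replaced by trace norms on small subsets, whatever weights are used.
\end{abstract}

\section{Introduction}\label{sec:intro}

We first fix the basic objects of Sobolev interpolation, cf.\ \cite{FIL14a,Shv14}. Let $m,d\ge1$ be integers and let $d<p<\infty$. The space $L^{m,p}(\R^d)$ consists of the functions whose weak derivatives of order $m$ lie in $L^p(\R^d)$. These functions are of class $C^{m-1}$. For a set $E\subset\R^d$ of $N$ points and data $f\in\R^E$, the \textit{trace seminorm} is
\[
|f|_E:=\inf\{\|\nabla^mF\|_p : F\in L^{m,p}(\R^d),\ F|_E=f\}.
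\]
Nothing is assumed about the position of the points. They may cluster at many scales or lie close to algebraic varieties.

A linear functional on $\R^E$ has \textit{depth} at most $k$ if it is a linear combination of at most $k$ point values. We ask whether every finite set $E$ admits functionals $\xi_1,\dots,\xi_L$ of depth at most $k$ such that
\begin{equation}\label{eq:goal}
L\le CN,\qquad C^{-1}|f|_E^p\le\sum_{l=1}^L|\xi_l(f)|^p\le C|f|_E^p\quad\text{for all }f\in\R^E,
\end{equation}
where $k$ and $C$ do not depend on $E$. Such functionals are a multivariate substitute for divided differences, which give \eqref{eq:goal} on the line \cite{dB75}.

For the spaces $C^m(\R^d)$, with a maximum in place of the sum, the corresponding statement follows from the \textit{finiteness principle}. This principle was put forward by Brudnyi and Shvartsman \cite{BS94} and proved in general by Fefferman \cite{Fef05}, who also obtained the count $O(N)$ \cite{Fef09}.

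For Sobolev spaces, the case $m=1$ is covered by \cite{Shv09,Shv17}. After work of Israel on $L^{2,p}(\R^2)$ \cite{Isr13}, Fefferman, Israel and Luli \cite{FIL14a,FIL16} constructed bounded linear extension operators for all $m$ and $d$. They also proved \eqref{eq:goal} with functionals of \textit{assisted} bounded depth. This means that each $\xi_l$ may use, besides boundedly many point values, boundedly many auxiliary functionals, whose depths are only known to add up to $O(N)$. For extension operators these assists cannot be removed \cite{FIL14b}. For the norm, Shvartsman \cite{Shv14} removed them when $m=d=2$. To our knowledge the question has remained open for all other pairs $m,d\ge2$.

In this paper we prove \eqref{eq:goal} for all $m$, $d$ and $p>d$, with a depth $k$ that depends only on $m$ and $d$ (Theorem \ref{th:main}). The same holds for $W^{m,p}(\R^d)$.

The tool comes from kernel approximation. Wenzel, Santin and Haasdonk \cite{WSH21} restrict a greedy selection to those points where the Power function is at least $\gamma$ times its maximum. Their observation is that this restriction alone guarantees stability, so that any second criterion may decide among the admissible points. In our problem the assists arise as solutions of overdetermined linear systems with boundedly many unknowns. We run the stabilized algorithm repeatedly on the equations of such a system, with a second criterion that prefers rarely used equations. This replaces one solution which depends on all equations by many solutions, each of which depends on a few.

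We obtain two further results. First, extension operators of bounded depth do exist if they are allowed to be random. Second, the most literal analogue of the finiteness principle, in which $|f|_E^p$ is compared with a weighted sum of the quantities $|f|_S^p$ over small subsets $S\subset E$, is false.

The geometric part of our proof follows the strategy of \cite{Fef05,FIL14a,Isr13}. The induction over sets of multiindices, the use of monotonic sets and the idea of keystones are due to these works, and related inductions appear in \cite{CFI22,CFIK20}. We need a form of this argument that exposes the linear systems, so we give a complete proof and use none of their theorems.

Section \ref{sec:background} collects standard estimates. Section \ref{sec:greedy} introduces the greedy selection and uses it to eliminate auxiliary variables. Section \ref{sec:bases} studies functions that vanish on $E$, and Section \ref{sec:main} proves the main theorem. Section \ref{sec:further} contains the two further results.

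\section{Sobolev interpolation and local estimates}\label{sec:background}

We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. Constants may depend on $m,d,p$ and on further parameters where this is stated, but never on $E$ or on the data. Balls are open.

Let $\M$ be the set of multiindices $\alpha$ with $|\alpha|\le m-1$, let $\Pol$ be the space of polynomials of degree at most $m-1$, and let $D:=\dim\Pol=\#\M$. The Taylor polynomial of $F$ at $x$ is $J_xF\in\Pol$. For a scale $r>0$ we put
\begin{align*}
\|F\|_{(r)}&:=\|\nabla^mF\|_p+r^{-m}\|F\|_p,\qquad
\|f\|_{E,r}:=\inf\{\|F\|_{(r)}:F|_E=f\},\\
|R|_{x,r}&:=\max_{\alpha\in\M}r^{|\alpha|+d/p-m}|\partial^\alpha R(x)|,\qquad R\in\Pol.
\end{align*}
Thus $\|\cdot\|_{E,1}$ is the trace norm of $W^{m,p}(\R^d)$. Functions are restricted to $E$ without change of notation. These norms change by bounded factors if $r$ is replaced by a comparable scale or $x$ is moved by $O(r)$. Moreover,
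\begin{equation}\label{eq:decay}
|R|_{x,r'}\le(r/r')^{1-d/p}\,|R|_{x,r}\qquad\text{for }r\le r'.
\end{equation}
The following estimates are the scaled Morrey and Sobolev inequalities combined with the Leibniz rule, see e.g.\ \cite{AF03}.

\begin{prop}\label{prop:sobolev}
Let $B$ be a ball or cube with $\diam B\approx r$, let $x,y\in B$, and fix $d<q\le p$. Let $\theta$ be smooth and supported in $B$, with $|\nabla^j\theta|\lesssim r^{-j}$ for $0\le j\le m$. Then every $F\in W^{m,p}_{\rm loc}(\R^d)$ satisfies
\begin{gather}
|J_xF-J_yF|_{x,r}\lesssim r^{d/p}\Big(\frac1{|B|}\int_B|\nabla^mF|^q\Big)^{1/q},\label{eq:morrey}\\
\|\theta F\|_{(r)}\lesssim\|\nabla^mF\|_{L^p(B)}+|J_xF|_{x,r}\lesssim\|\nabla^mF\|_{L^p(B)}+r^{-m}\|F\|_{L^p(B)}.\label{eq:cutoff}
\end{gather}
In particular, if $E\subset\frac23B$, $F|_E=f$ and $R\in\Pol$, then
\begin{equation}\label{eq:localtrace}
\|f-R\|_{E,r}\lesssim\|\nabla^mF\|_{L^p(B)}+|J_xF-R|_{x,r}.
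\end{equation}
\end{prop}

We call a seminorm on $\R^E$ \textit{$(k,C)$-sparse} if it satisfies \eqref{eq:goal} in place of $|\cdot|_E$, with functionals of depth at most $k$. If $E$ has at most one point, every seminorm is $(1,1)$-sparse. Sparsity can be checked locally.

\begin{lemma}\label{lem:local}
Let $0<\varepsilon\le1$. If $\|\cdot\|_{E\cap B,r}$ is $(k,C)$-sparse for every ball $B$ of diameter $\varepsilon r$, then $\|\cdot\|_{E,r}$ is $(k,C')$-sparse, where $C'$ depends on $C$ and $\varepsilon$.
\end{lemma}

\begin{proof}
Take a smooth partition of unity $(\theta_j)$ subordinate to a lattice of such balls $B_j$, where the $2B_j$ have bounded overlap. If $F_j$ extends $f$ from $E\cap B_j$, then $\sum_j\theta_jF_j$ extends $f$ from $E$. Conversely, an extension from $E$ can be cut off between $B_j$ and $2B_j$. By \eqref{eq:cutoff} we get $\|f\|_{E,r}^p\approx\sum_j\|f\|^p_{E\cap B_j,r}$. Finally, $\sum_j\#(E\cap B_j)\lesssim\#E$.
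\end{proof}

We also need expander graphs \cite{Alo21,HLW06}. For every $L\ge1$ there is a graph $G_L$ on $\{1,\dots,L\}$ with degrees bounded by an absolute constant, in which at least $c\,\#U$ edges leave each set $U$ of at most $L/2$ vertices. Here $c>0$ is absolute. The next consequence is well known, see \cite{Mat97}.

\begin{lemma}\label{lem:expander}
For all $y\in\R^L$ we have $\min_{a\in\R}\sum_s|y_s-a|^p\lesssim\sum_{\{s,s'\}\in G_L}|y_s-y_{s'}|^p$.
\end{lemma}

\begin{proof}
We may assume that $0$ is a median of $y$. Integrating the expansion property over the level sets of $(y_+)^p$ and $(y_-)^p$ gives
\[
c\sum_s|y_s|^p\le p\sum_{\{s,s'\}\in G_L}|y_s-y_{s'}|\max(|y_s|,|y_{s'}|)^{p-1}.
\]
H\"older's inequality and the bound on the degrees give the claim.
\end{proof}

\section{Stabilized greedy elimination}\label{sec:greedy}

Our formulas will at first contain an infimum over auxiliary polynomials. The next example shows why these cannot be eliminated by solving one fixed subsystem.

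\begin{example}
Consider $\inf_{a\in\R}\sum_{l=1}^L|y_l-a|^p$. Substituting the mean of $y$ for $a$ changes this quantity by a bounded factor, but every term then has depth $L$. Substituting $a=y_1$ gives terms of depth two. However, for $y=(1,0,\dots,0)$ their sum is $L-1$, while the infimum is at most $1$. The first equation has been used too often.
\end{example}

\subsection{Selection of the subsystems}

Let $W$ be a space of dimension $1\le n\le D$, and let $u_1,\dots,u_L$ be linear functionals that span its dual. By John's theorem, $W$ has a Euclidean norm $|\cdot|$ with
\begin{equation}\label{eq:john}
|R|\le\Big(\sum_l|u_l(R)|^p\Big)^{1/p}\le\sqrt D\,|R|,\qquad R\in W.
\end{equation}
We use it to identify functionals with vectors. On $\Omega:=\{l:u_l\ne0\}$ put $e_l:=u_l/|u_l|$ and $\omega_l:=|u_l|^p$. Expanding each $u_l$ in an orthonormal basis and applying Minkowski's inequality gives
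\begin{equation}\label{eq:mass}
\sum_l\omega_l\le D^{3p/2}.
\end{equation}
The Power function of the kernel $(l,l')\mapsto\langle e_l,e_{l'}\rangle$ for a set $S\subset\Omega$ is
\[
P_S(l)=\dist\big(e_l,\operatorname{span}\{e_i:i\in S\}\big)\le1.
\]
We apply the $\gamma$-stabilized algorithm of \cite{WSH21} to this kernel.

\begin{definition}\label{def:greedy}
Let $\gamma:=\frac12D^{-3/2}$. We perform $L$ rounds. Each round starts from $S=\emptyset$ and consists of $n$ steps. A step adds to $S$ an index that maximizes
\[
\eta(l):=\frac{\omega_l}{1+c_l}\qquad\text{over}\qquad\Omega_\gamma(S):=\{l\in\Omega:P_S(l)\ge\gamma\max_\Omega P_S\},
\]
where $c_l$ counts how often $l$ has been chosen so far, in all rounds together. The set produced in round $s$ is denoted by $S_s$.
\end{definition}

\begin{lemma}\label{lem:greedy}
For $y\in\R^L$ and each $s$, the equations $u_l(R)=y_l$, $l\in S_s$, have a unique solution $R^s(y)\in W$. For every $R\in W$,
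\[
\frac1L\sum_{s=1}^L|R^s(y)-R|^p\lesssim\sum_{l=1}^L|y_l-u_l(R)|^p.
\]
\end{lemma}

\begin{proof}
Let $\#S<n$, and take a unit vector $v$ orthogonal to all $e_i$ with $i\in S$. Then $|\langle e_l,v\rangle|\le P_S(l)$, so \eqref{eq:john} and \eqref{eq:mass} give
\[
1\le\sum_l\omega_lP_S(l)^p\le2^{-p}+\sum_{l:\,P_S(l)\ge\gamma}\omega_l .
\]
Hence $\max P_S\ge\gamma$, and $\Omega_\gamma(S)$ has total weight at least $1/2$. We use these two facts in turn.
\begin{enumerate}[label=\roman*.]
\item Every chosen index has $P_S(l)\ge\gamma^2$. The matrix with the unit rows $e_l$, $l\in S_s$, therefore has a determinant of modulus at least $\gamma^{2D}$, and its inverse is bounded in terms of $D$. Thus $R^s(y)$ is well defined, and
\begin{equation}\label{eq:oneround}
|R^s(y)-R|^p\lesssim\sum_{l\in S_s}\omega_l^{-1}|y_l-u_l(R)|^p.
\end{equation}
\item At all times $\sum_l(1+c_l)\le(D+1)L$. So the chosen index satisfies $\eta(l)\ge1/(2(D+1)L)$. Applying this at the last time that $l$ is chosen shows that $l$ belongs to at most $2(D+1)L\omega_l$ of the sets $S_s$.
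\end{enumerate}
Averaging \eqref{eq:oneround} over $s$ now proves the estimate.
\end{proof}

\subsection{Elimination of auxiliary variables}

We can now eliminate many blocks of variables at once. The depth grows by a factor that is independent of their number.

\begin{theorem}\label{th:elim}
Let $I$ and $Z$ be finite sets, and let $W_z$, $z\in Z$, be spaces of dimension at most $D$. For $f\in\R^E$ and $\mathbf R=(R_z)\in\prod_zW_z$ let
\[
\Phi(f,\mathbf R)=\sum_{j\in I}\Big|a_j(f)-\sum_{z\in Z}v_{jz}(R_z)\Big|^p,
\]
where the $a_j$ and $v_{jz}$ are linear functionals. Assume the following.
\begin{enumerate}[label=\roman*.]
\item For each $j$, we have $v_{jz}\ne0$ for at most two $z$.
\item There are disjoint sets $I_z\subset I$ such that $v_{jz'}=0$ for $j\in I_z$ and $z'\ne z$.
\item For all $z$ and $R\in W_z$, we have $\sum_{j\in I}|v_{jz}(R)|^p\le K_0\sum_{j\in I_z}|v_{jz}(R)|^p$.
\end{enumerate}
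Then there are $O(\#I)$ functionals $\xi_l$, each a linear combination of at most $2D+1$ of the $a_j$, such that
\[
\sum_l|\xi_l(f)|^p\approx\inf_{\mathbf R}\Phi(f,\mathbf R)\qquad\text{for all }f.
\]
The constants depend only on $D$, $p$ and $K_0$.
\end{theorem}

\begin{proof}
By the third assumption we may pass to the quotient of $W_z$ by the common kernel of the $v_{jz}$, $j\in I_z$. We discard trivial quotients. Apply Lemma \ref{lem:greedy} to these $L_z:=\#I_z$ functionals with right hand sides $a_j(f)$. This gives a Euclidean norm on $W_z$ and linear maps $f\mapsto R_z^s(f)$, $1\le s\le L_z$. Each map uses at most $D$ of the $a_j$, and
\begin{equation}\label{eq:Delta}
\Delta(f,\mathbf R):=\sum_z\frac1{L_z}\sum_s|R_z^s(f)-R_z|^p\lesssim\Phi(f,\mathbf R).
\end{equation}

Next we distribute the solutions $R^s_z$ among the terms of $\Phi$. Put $\mu_{jz}:=|v_{jz}|^p$. As in \eqref{eq:mass}, the third assumption gives $\sum_j\mu_{jz}\le K_0D^{3p/2}$. For fixed $z$, divide $[0,1)$ into consecutive intervals, one for each $j$ with $\mu_{jz}>0$, of lengths proportional to $\mu_{jz}$. Divide it also into $L_z$ equal cells. For $t\in[0,1)$, let $s_{jz}(t)$ be the number of the cell containing the point at relative position $t$ in the interval of $j$. If $\mu_{jz}=0$, set $s_{jz}:=1$. For fixed $z$ these step functions have fewer than $L_z$ jumps in total, and
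\begin{equation}\label{eq:load}
\sum_j\mu_{jz}\,|\{t:s_{jz}(t)=s\}|=\frac1{L_z}\sum_j\mu_{jz}\lesssim\frac1{L_z}\qquad\text{for every }s.
\end{equation}
Define
\begin{align*}
\Psi_1(f)&:=\sum_j\int_0^1\Big|a_j(f)-\sum_zv_{jz}\big(R_z^{s_{jz}(t)}(f)\big)\Big|^p\,dt,\\
\Psi_2(f)&:=\sum_z\frac1{L_z}\sum_{\{s,s'\}\in G_{L_z}}\|R_z^s(f)-R_z^{s'}(f)\|_{\ell^p}^p,
\end{align*}
where the $\ell^p$ norm refers to an orthonormal basis of $W_z$. Both are sums of $p$-th powers of moduli of linear functionals, each of which combines at most $2D+1$ of the $a_j$. There are at most $\#I+\sum_zL_z\le2\,\#I$ terms in $\Psi_1$, and $O(\#I)$ terms in $\Psi_2$.

By the first assumption and \eqref{eq:load},
\[
\sum_j\int_0^1\Big|\sum_zv_{jz}\big(R_z^{s_{jz}(t)}(f)-R_z\big)\Big|^pdt\lesssim\Delta(f,\mathbf R).
\]
Therefore, for every $\mathbf R$,
\[
\Psi_1(f)\lesssim\Phi(f,\mathbf R)+\Delta(f,\mathbf R),\qquad\Phi(f,\mathbf R)\lesssim\Psi_1(f)+\Delta(f,\mathbf R).
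\]
The graphs have bounded degree, so $\Psi_2\lesssim\Delta$. Together with \eqref{eq:Delta}, the first inequality gives $\Psi_1+\Psi_2\lesssim\inf_{\mathbf R}\Phi$. Conversely, Lemma \ref{lem:expander}, applied to each coordinate of each block, provides an $\mathbf R$ with $\Delta(f,\mathbf R)\lesssim\Psi_2(f)$. The second inequality then gives $\inf_{\mathbf R}\Phi\lesssim\Psi_1+\Psi_2$.
\end{proof}

\begin{rem}\label{rem:random}
Choose each $s_z\in\{1,\dots,L_z\}$ uniformly at random, and put $\mathbf R(f):=(R_z^{s_z}(f))_z$. The first assumption and the bound on $\sum_j\mu_{jz}$ give $\Phi(f,\mathbf R(f))\lesssim\Phi(f,\mathbf R)+\sum_z|R_z^{s_z}(f)-R_z|^p$ for every $\mathbf R$. Hence \eqref{eq:Delta} yields $\mathbb E\,\Phi(f,\mathbf R(f))\lesssim\inf_{\mathbf R}\Phi(f,\mathbf R)$.
\end{rem}

Averages over solutions of square subsystems are classical in least squares, and they underlie volume sampling \cite{DW18}. Sums of differences are thinned out in graph sparsification \cite{BSS12}, whose connection with trace norms already appears in \cite{Shv14}.

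\section{Functions that vanish on the data points}\label{sec:bases}

The induction in the next section is governed by the derivatives that can be changed cheaply without changing the data. The \textit{weight} of a set $A\subset\M$ is
\begin{equation}\label{eq:weight}
w(A):=\sum_{\alpha\in A}(m-|\alpha|)=\sum_{j=0}^{m-1}\#\{\alpha\in A:|\alpha|\le j\}.
\end{equation}
Its largest value $w_*:=\binom{m+d}{d+1}$ is attained only by $A=\M$. We call $A$ \textit{monotonic} if $\alpha\in A$ and $\alpha+\beta\in\M$ imply $\alpha+\beta\in A$ for every multiindex $\beta$.

\begin{definition}
An \textit{$(A,K)$-basis} for $E$ at the point $x$ and the scale $r$ is a family of functions $\varphi_\alpha\in W^{m,p}(\R^d)$, $\alpha\in A$, such that
\[
\varphi_\alpha|_E=0,\qquad\partial^\beta\varphi_\alpha(x)=\delta_{\alpha\beta}\quad(\beta\in A),\qquad\|\varphi_\alpha\|_{(r)}\le Kr^{|\alpha|+d/p-m}.
\]
\end{definition}

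A basis for $E$ is also a basis for each subset of $E$. The substitution $y\mapsto r^{-|\alpha|}\varphi_\alpha(x+ry)$ reduces to $x=0$ and $r=1$ without changing $K$. The first lemma shows that $A$ can be taken monotonic.

\begin{lemma}\label{lem:monotone}
For every $K$ there is a $K_1$ with the following property. If $E$ has an $(A,K)$-basis at $x$ and scale $1$, then it has an $(A',K_1)$-basis at $x$ and scale $1$, where $A'$ is monotonic and $w(A')\ge w(A)$.
\end{lemma}

\begin{proof}
We may assume $x=0$ and $A\ne\emptyset$. By \eqref{eq:cutoff}, the tuple $(J_0\varphi_\alpha)$ lies in the compact set of all $(R_\alpha)\in\Pol^A$ with $|R_\alpha|_{0,1}\le CK$ and $\partial^\beta R_\alpha(0)=\delta_{\alpha\beta}$ for $\alpha,\beta\in A$.

Fix any tuple in this set, and let $V$ be the span of the polynomials $J_0(y^\kappa R_\alpha)$, $\kappa\in\M$, $\alpha\in A$. Order the multiindices first by length and then lexicographically. For $0\ne R\in V$ take the least $\beta$ with $\partial^\beta R(0)\ne0$, and let $A'$ be the set of indices obtained in this way. The order is compatible with addition, and $V$ is invariant under $R\mapsto J_0(y^\kappa R)$. Hence $A'$ is monotonic.

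By Gaussian elimination, the map $R\mapsto(\partial^\beta R(0))_{\beta\in A'}$ is a bijection from $V$ to $\R^{A'}$, and $\#\{\beta\in A':|\beta|\le j\}$ is the dimension of the truncation of $V$ to degree $j$. The truncations of the $R_\alpha$ with $|\alpha|\le j$ are linearly independent. So \eqref{eq:weight} gives $w(A')\ge w(A)$.

Now consider all determinants $\det\big(\partial^\beta(y^{\kappa_i}R_{\alpha_i})(0)\big)_{\beta\in A',\,1\le i\le\#A'}$, where $A'$ is monotonic with $w(A')\ge w(A)$, and where $\kappa_i\in\M$, $\alpha_i\in A$. We have shown that their largest modulus is positive at every tuple. By continuity and compactness it is at least some $c(K)>0$.

Take a maximizing choice for the tuple $(J_0\varphi_\alpha)$, and a fixed cutoff function $\chi$ that equals $1$ near $0$. Inverting the corresponding matrix gives the required basis as bounded linear combinations of the functions $\chi y^{\kappa_i}\varphi_{\alpha_i}$.
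\end{proof}

The second lemma describes two situations in which the weight increases at a smaller scale. By \eqref{eq:cutoff} there is a number $\Lambda=\Lambda(K)\ge1$ that bounds the moduli of all minors of the matrix $(\partial^\beta\varphi_\alpha(x))_{\beta\in\M,\alpha\in A}$, for every $(A,K)$-basis at $x$ and scale $1$.

\begin{lemma}\label{lem:improve}
Let $(\varphi_\alpha)$ be an $(A,K)$-basis for $E$ at $x$ and scale $1$. Let $0<r\le1$, and assume one of the following conditions.
\begin{enumerate}[label=(\alph*)]
\item We have $r^{|\beta|-|\alpha|}|\partial^\beta\varphi_\alpha(x)|>\Lambda$ for some $\alpha\in A$ and $\beta\in\M$.
\item Some $G\in W^{m,p}_{\rm loc}(\R^d)$ vanishes on $E\cap B(x,r)$ and satisfies
\[
\partial^\alpha G(x)=0\quad(\alpha\in A),\qquad\|\nabla^mG\|_{L^p(B(x,r))}<|J_xG|_{x,r}.
\]
\end{enumerate}
Then $E$ has an $(A',K')$-basis at $x$ and scale $r$, where $w(A')>w(A)$ and $K'=K'(K)$. Each of the two conditions remains true when $r$ is decreased.
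\end{lemma}

\begin{proof}
In (a) we must have $|\beta|<|\alpha|$. This and \eqref{eq:decay} give the last assertion.

Put $\psi_\alpha(y):=r^{-|\alpha|}\varphi_\alpha(x+ry)$ and $M:=(\partial^\beta\psi_\alpha(0))_{\beta\in\M,\alpha\in A}$. Then $\|\nabla^m\psi_\alpha\|_p\le K$, and the submatrix $M_A$ with rows in $A$ is the identity. It suffices to find functions $\psi'_\alpha$, $\alpha\in A'$, that vanish on $B(0,1)\cap r^{-1}(E-x)$, satisfy $\partial^\beta\psi'_\alpha(0)=\delta_{\alpha\beta}$ for $\beta\in A'$, and have $|J_0\psi'_\alpha|_{0,1}+\|\nabla^m\psi'_\alpha\|_{L^p(B(0,1))}$ bounded in terms of $K$. Indeed, we can then cut them off by \eqref{eq:cutoff} and scale back.
\begin{enumerate}[label=\roman*.]
\item Assume (a). Choose $A'$ with $\#A'=\#A$ such that $|\det M_{A'}|$ is maximal. Each entry of $M$ outside $M_A$ is, up to sign, such a minor. So the maximum exceeds $\Lambda$. On the other hand, scaling gives $|\det M_{A'}|\le r^{w(A)-w(A')}\Lambda$. Hence $w(A')>w(A)$.

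By Cramer's rule and maximality, all entries of $MM_{A'}^{-1}$ have modulus at most $1$. The rows of this matrix indexed by $A$ form $M_{A'}^{-1}$. Thus the functions $(\psi'_\alpha):=(\psi_\alpha)M_{A'}^{-1}$ have the required properties.

\item Assume (b) but not (a). Then the entries of $M$ are bounded by $\Lambda$. Let $\psi'_{\beta_0}$ be a multiple of $G(x+r\,\cdot)$, with $\beta_0$ and the factor chosen such that $|J_0\psi'_{\beta_0}|_{0,1}=\partial^{\beta_0}\psi'_{\beta_0}(0)=1$. Then $\beta_0\notin A$ and $\|\nabla^m\psi'_{\beta_0}\|_{L^p(B(0,1))}<1$. We take $A':=A\cup\{\beta_0\}$ and $\psi'_\alpha:=\psi_\alpha-\partial^{\beta_0}\psi_\alpha(0)\,\psi'_{\beta_0}$ for $\alpha\in A$.\qedhere
\end{enumerate}
\end{proof}

\section{Sparsity of the trace norm}\label{sec:main}

This section proves the following statement by downward induction on $w$. Its case $w=0$ gives the main theorem. We put $k_w:=(2D+1)^{w_*-w}$.

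\begin{prop}\label{prop:induction}
For every integer $0\le w\le w_*$ and every $K$ there is a constant $C$ with the following property. Suppose that a finite set $E$ has, at each $x\in E$, an $(A_x,K)$-basis at scale $r$ with $w(A_x)\ge w$. Then $\|\cdot\|_{E,r}$ is $(k_w,C)$-sparse.
\end{prop}

If $w=w_*$, then $E$ is empty, since $\varphi_0(x)=1$ is impossible for $x\in E$. So let $w<w_*$, and assume the statement for $w+1$ and all values of $K$. Until the end of the induction step, constants may depend on $K$.

\subsection{Decomposition of the point set}\label{sec:decomp}

\paragraph{A common basis.} By scaling we take $r=1$. Let $K_1$ be given by Lemma \ref{lem:monotone}. By Proposition \ref{prop:sobolev} there is $\varepsilon=\varepsilon(K)\le1$ such that $|\partial^\beta\varphi(x)-\partial^\beta\varphi(y)|\le1/(2D)$ whenever $\|\varphi\|_{(1)}\le K_1$, $\beta\in\M$ and $|x-y|\le\varepsilon$. By Lemma \ref{lem:local} we may assume that $E$ is nonempty with $\diam E\le\varepsilon$.

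Fix an $(A,K_1)$-basis $(\varphi_\alpha)$ at one point of $E$, with $A$ monotonic and $w(A)\ge w$. At every $x\in E$ the matrix $(\partial^\beta\varphi_\alpha(x))_{\alpha,\beta\in A}$ is within $1/2$ of the identity. Inverting it gives an $(A,2DK_1)$-basis $(\varphi^x_\alpha)$ at $x$, which consists of bounded linear combinations of the $\varphi_\alpha$. Put
\[
W:=\{R\in\Pol:\partial^\alpha R\equiv0\text{ for all }\alpha\in A\}.
\]
Since $A$ is monotonic, $R\in\Pol$ belongs to $W$ as soon as all $\partial^\alpha R$, $\alpha\in A$, vanish at one common point.

\paragraph{Free points.} We call $x\in E$ \textit{free at scale} $r\in(0,1]$ if $E\cap B(x,r)=\{x\}$, or if the basis $(\varphi_\alpha^x)$ satisfies (a) or (b) of Lemma \ref{lem:improve}. This property persists when $r$ is decreased. Let $r_x\in(0,1]$ be the supremum of the scales at which $x$ is free. We claim:
\begin{equation}\label{eq:free}
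\text{if all points of $E'\subset E$ are free at scale $r$, then $\|\cdot\|_{E',r}$ is $(k_{w+1},C)$-sparse.}
\end{equation}
By Lemma \ref{lem:local} we may assume that $E'$ lies in a ball of diameter $r$, and that it has at least two points. Then each of its points satisfies (a) or (b). Lemma \ref{lem:improve} and the induction hypothesis now give the claim.

If all points of $E$ are free at scale $1/2$, then \eqref{eq:free} completes the induction step. Hence we assume $\min_xr_x\le1/2$.

\paragraph{Keystones.} Go through $E$ in order of nondecreasing $r_x$. Put $x$ into a set $Z$ if $B(x,3r_x)$ misses the corresponding balls of all points put into $Z$ before. Then
\begin{equation}\label{eq:vitali}
\text{for each $x\in E$ there is $z\in Z$ with $r_z\le r_x$ and $|x-z|\le6r_x$.}
\end{equation}
Every $z\in Z$ has $r_z\le1/2$. For the first one this is our assumption, and for the others disjointness gives $3r_z\le\diam E$.

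Put $E_z:=E\cap B(z,2r_z)$. Every $x\in E_z$ has $r_x\ge r_z/6$, since otherwise \eqref{eq:vitali} would give a second point of $Z$ in $B(z,3r_z)$. So all points of $E_z$ are free at scale $r_z/7$, and by \eqref{eq:free} the norm $\|\cdot\|_{E_z,r_z}$ is $(k_{w+1},C)$-sparse.

The next lemma shows that the values on $E_z$ control a polynomial in $W$.

\begin{lemma}\label{lem:keystone}
Let $z\in Z$. Then
\begin{align}
|J_z\varphi_\alpha^z|_{z,r}&\lesssim r^{|\alpha|+d/p-m}&&\text{for }\alpha\in A,\ r_z\lesssim r\lesssim1,\label{eq:transversal}\\
|R|_{z,r_z}&\lesssim\|R\|_{E_z,r_z}&&\text{for }R\in W.\label{eq:determined}
\end{align}
\end{lemma}

\begin{proof}
For $2r_z\le r\le1$ the point $z$ is not free. The failure of (a) gives \eqref{eq:transversal} for these scales, and hence for all comparable ones.

Now put $r:=2r_z$, and let $H\in W^{m,p}(\R^d)$ agree with $R$ on $E_z$. The function
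\[
G:=R-H+\sum_{\alpha\in A}\partial^\alpha H(z)\,\varphi_\alpha^z
\]
vanishes on $E_z$, and $\partial^\alpha G(z)=0$ for $\alpha\in A$. Since (b) fails, $|J_zG|_{z,r}\le\|\nabla^mG\|_p$. By \eqref{eq:cutoff} we have $|\partial^\alpha H(z)|\lesssim r^{m-|\alpha|-d/p}\|H\|_{(r)}$ for all $\alpha\in\M$. As $r\le1$, this gives $\|\nabla^mG\|_p\lesssim\|H\|_{(r)}$. With \eqref{eq:transversal} it also gives $|R-J_zG|_{z,r}\lesssim\|H\|_{(r)}$. Taking the infimum over $H$ proves \eqref{eq:determined}.
\end{proof}

\paragraph{Cubes.} The function $\rho(y):=\min_{z\in Z}(r_z+|y-z|)$ is positive and $1$-Lipschitz. The maximal dyadic cubes $Q$ with $r_Q:=\diam Q\le\frac1{10}\inf_Q\rho$ tile $\R^d$, and from now on $Q,Q'$ denote such cubes. By maximality and the Lipschitz property,
\begin{equation}\label{eq:whitney}
9r_Q\le\rho\le23r_Q\qquad\text{on }3Q.
\end{equation}
Thus the cubes $3Q$ have bounded overlap. We write $Q\sim Q'$ if $2Q$ and $2Q'$ meet. Such cubes have comparable size, so each cube has boundedly many neighbours. Let $x_Q$ be the centre of $Q$, and put $|R|_Q:=|R|_{x_Q,r_Q}$ and $E_Q:=E\cap2Q$.

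For $x\in E_Q$, \eqref{eq:vitali} and \eqref{eq:whitney} give $9r_Q\le\rho(x)\le7r_x$. Hence $r_Q<1$, and $x$ is free at scale $r_Q$. By \eqref{eq:free}, the norm $\|\cdot\|_{E_Q,r_Q}$ is $(k_{w+1},C)$-sparse.

We assign a keystone to each cube by farthest point selection. Order $Z=\{z_1,z_2,\dots\}$ such that each $z_i$, $i\ge2$, has maximal distance $h_i$ from its predecessors, and put $h_1:=\infty$. Let $z(Q)$ be a point of $\{z_i:h_i\ge r_Q\}$ nearest to $x_Q$.

\begin{lemma}\label{lem:count}
We have $|z(Q)-x_Q|\lesssim r_Q$ and $r_{z(Q)}\lesssim r_Q$. The set $\mathcal N$ of pairs $Q\sim Q'$ with $z(Q)\ne z(Q')$ has $O(\#Z)$ elements, and $r_Q\lesssim1$ for all these pairs.
\end{lemma}

\begin{proof}
By \eqref{eq:whitney} there is $z\in Z$ with $r_z+|z-x_Q|\le23r_Q$. Every point of $Z$ is within $r_Q$ of $\{z_i:h_i\ge r_Q\}$, so $|z(Q)-x_Q|\le24r_Q$. Either $z(Q)=z$, or disjointness gives $3r_{z(Q)}\le|z(Q)-z|\le47r_Q$. This proves the first two bounds.

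For a pair in $\mathcal N$, let $z_i$ be the later of its two keystones. Then
\[
\min(r_Q,r_{Q'})\le h_i\le|z(Q)-z(Q')|\lesssim r_Q.
\]
So both cubes have size comparable to $h_i\le1$ and lie within $O(h_i)$ of $z_i$. For each $i$ there are boundedly many such pairs.
\end{proof}

\subsection{A formula with auxiliary polynomials}

For $\mathbf R=(R_z)\in W^Z$ define
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi(f,\mathbf R):={}&\sum_{z\in Z}\|f-R_z\|_{E_z,r_z}^p+\sum_Q\|f-R_{z(Q)}\|_{E_Q,r_Q}^p\\
&+\sum_{(Q,Q')\in\mathcal N}|R_{z(Q)}-R_{z(Q')}|_Q^p+|R_{z_1}|_{z_1,1}^p .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:latent}
For all $f\in\R^E$ we have $\|f\|_{E,1}^p\approx\inf_{\mathbf R\in W^Z}\Phi(f,\mathbf R)$.
\end{lemma}

\begin{proof}
We treat the two inequalities in turn.
\begin{enumerate}[label=\roman*.]
\item Fix $\mathbf R$. Let $H_Q$ extend $f-R_{z(Q)}$ from $E_Q$, with $H_Q:=0$ if $E_Q$ is empty. Take a partition of unity $(\theta_Q)$ with $\theta_Q$ supported in $2Q$ and $|\nabla^j\theta_Q|\lesssim r_Q^{-j}$ for $j\le m$. Then $F_0:=\sum_Q\theta_Q(R_{z(Q)}+H_Q)$ agrees with $f$ on $E$. On $Q$ we have
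\[
F_0-R_{z(Q)}=\sum_{Q'\sim Q}\theta_{Q'}\big(R_{z(Q')}-R_{z(Q)}+H_{Q'}\big).
\]
So \eqref{eq:cutoff} gives $\|\nabla^mF_0\|_p^p\lesssim\sum_Q\|H_Q\|_{(r_Q)}^p+\Phi(f,\mathbf R)$.

Take $y$ with $\dist(y,E)=30$. By \eqref{eq:whitney}, only cubes with $r_Q>1$ contribute to $F_0$ near $y$. They have $E_Q=\emptyset$ and $z(Q)=z_1$, so $J_yF_0=R_{z_1}$. Let $\chi$ be a standard cutoff function that equals $1$ on $B(z_1,2)$ and is supported in $B(z_1,40)$. Another application of \eqref{eq:cutoff} gives
\begin{equation}\label{eq:patch}
\|\chi F_0\|_{(1)}^p\lesssim\sum_Q\|H_Q\|_{(r_Q)}^p+\Phi(f,\mathbf R).
\end{equation}
Taking the infimum over the $H_Q$ yields $\|f\|_{E,1}^p\lesssim\Phi(f,\mathbf R)$.

\item Let $F\in W^{m,p}(\R^d)$ extend $f$. For $z\in Z$ put
\[
F_z:=F-\sum_{\alpha\in A}\partial^\alpha F(z)\,\varphi_\alpha^z,\qquad R_z:=J_zF_z .
\]
Then $F_z$ extends $f$, and $R_z\in W$. All $F_z$ share the majorant
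\[
|\nabla^mF_z|\lesssim g:=|\nabla^mF|+\|F\|_{(1)}\sum_{\alpha\in A}|\nabla^m\varphi_\alpha|,\qquad\|g\|_p\lesssim\|F\|_{(1)}.
\]
Let $q:=(d+p)/2$, let $(g^*)^q$ be the Hardy--Littlewood maximal function of $g^q$, and put $b_Q:=\|g^*\|_{L^p(3Q)}$. The maximal theorem in $L^{p/q}$ and the bounded overlap give $\sum_Qb_Q^p\lesssim\|F\|_{(1)}^p$. If $y,y'$ lie within $O(r_Q)$ of $Q$, then \eqref{eq:morrey} gives, for every $z$,
\begin{equation}\label{eq:osc}
|J_yF_z-J_{y'}F_z|_Q\lesssim r_Q^{d/p}\inf_Qg^*\lesssim b_Q .
\end{equation}

We now bound the four parts of \eqref{eq:Phi}. By \eqref{eq:localtrace} we have $\|f-R_z\|_{E_z,r_z}\lesssim\|g\|_{L^p(B(z,3r_z))}$, and these balls are disjoint. For $z=z(Q)$, \eqref{eq:localtrace} and \eqref{eq:osc} give
\[
\|f-R_z\|_{E_Q,r_Q}\lesssim\|g\|_{L^p(3Q)}+|J_{x_Q}F_z-J_zF_z|_Q\lesssim b_Q .
\]
Next let $(Q,Q')\in\mathcal N$, $z=z(Q)$ and $z'=z(Q')$. The difference $F_z-F_{z'}$ lies in the span of the $\varphi_\alpha$. Comparing derivatives at $z'$ shows that
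\[
F_z-F_{z'}=\sum_{\alpha\in A}\partial^\alpha F_z(z')\,\varphi_\alpha^{z'} .
\]
For $\alpha\in A$ we have $\partial^\alpha R_z\equiv0$. So \eqref{eq:osc} gives
\[
|\partial^\alpha F_z(z')|=|\partial^\alpha(J_{z'}F_z-J_zF_z)(z')|\lesssim r_Q^{m-|\alpha|-d/p}\,b_Q .
\]
By Lemma \ref{lem:count} we may use \eqref{eq:transversal} at $z'$ with $r=r_Q$. It follows that $|J_{z'}F_z-R_{z'}|_Q\lesssim b_Q$, and then \eqref{eq:osc} gives $|R_z-R_{z'}|_Q\lesssim b_Q$. Finally, $|R_{z_1}|_{z_1,1}\lesssim\|F_{z_1}\|_{(1)}\lesssim\|F\|_{(1)}$. Altogether $\Phi(f,\mathbf R)\lesssim\|F\|_{(1)}^p$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Removal of the polynomials}

\begin{proof}[End of the proof of Proposition \ref{prop:induction}]
In \eqref{eq:Phi}, replace each local trace norm by its sparse formula from Section \ref{sec:decomp}. In each polynomial norm, replace the maximum over $\alpha$ by the $\ell^p$ norm. This changes $\Phi$ by a bounded factor and brings it into the form required by Theorem \ref{th:elim}, with $W_z=W$ and with functionals $a_j$ of depth at most $k_{w+1}$. The number of terms is
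\[
\lesssim\sum_z\#E_z+\sum_Q\#E_Q+\#\mathcal N+1\lesssim\#E.
\]
Let $I_z$ consist of the terms that come from $\|f-R_z\|^p_{E_z,r_z}$. The first two assumptions of Theorem \ref{th:elim} are then clear.

For the third one, set $f=0$, $R_z=R$ and $R_{z'}=0$ for $z'\ne z$. By \eqref{eq:localtrace} we have $\|R\|_{E_Q,r_Q}\lesssim|R|_Q$, and therefore
\[
\Phi(0,\mathbf R)\lesssim\|R\|^p_{E_z,r_z}+\sum_{Q:\,z(Q)=z}|R|_Q^p+|R|_{z,1}^p .
\]
By Lemma \ref{lem:count}, the sum contains boundedly many cubes of each dyadic size, and all of them have $r_Q\gtrsim r_z$. By \eqref{eq:decay}, its terms satisfy $|R|_Q^p\lesssim(r_z/r_Q)^{p-d}|R|^p_{z,r_z}$. Summing the geometric series and using \eqref{eq:determined}, we get $\Phi(0,\mathbf R)\lesssim\|R\|^p_{E_z,r_z}$. This is the third assumption.

Theorem \ref{th:elim} and Lemma \ref{lem:latent} now show that $\|\cdot\|_{E,1}$ is $((2D+1)k_{w+1},C)$-sparse, which completes the induction.
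\end{proof}

We arrive at the main result.

\begin{theorem}\label{th:main}
Let $m,d\ge1$ and $d<p<\infty$, and put
\[
D=\binom{m+d-1}{d},\qquad k=(2D+1)^{\binom{m+d}{d+1}+1}.
\]
There is a constant $C=C(m,d,p)$ with the following property. For every finite set $E\subset\R^d$ there are $L\le C\,\#E$ linear functionals $\xi_l$, each depending on at most $k$ values of the data, such that
\[
C^{-1}|f|_E^p\le\sum_{l=1}^L|\xi_l(f)|^p\le C|f|_E^p\qquad\text{for all }f\in\R^E.
\]
The same statement holds for the trace norm of $W^{m,p}(\R^d)$.
\end{theorem}

\begin{proof}
For $w=0$ the hypothesis of Proposition \ref{prop:induction} holds with $A_x=\emptyset$. So $\|\cdot\|_{E,r}$ is $(k_0,C)$-sparse for all $E$ and $r$, which covers $W^{m,p}(\R^d)$.

For the seminorm we may assume $r:=\diam E>0$. Clearly $|f|_E\le\|f-R\|_{E,r}$ for every $R\in\Pol$. Conversely, \eqref{eq:localtrace} with $R=J_xF$ gives $\inf_R\|f-R\|_{E,r}\lesssim|f|_E$. Hence
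\[
|f|_E^p\approx\inf_{R\in\Pol}\sum_j|a_j(f)-a_j(R|_E)|^p,
\]
where the $a_j$ form a sparse formula for $\|\cdot\|_{E,r}$. We apply Theorem \ref{th:elim} once more, with the single block $\Pol$ and $I_z=I$.
\end{proof}

The kernel of $|\cdot|_E$ has dimension at most $D$, so at least $\#E-D$ functionals are needed. The number of terms is thus of optimal order.

\section{Extension operators and finiteness principles}\label{sec:further}

We now draw two consequences. A linear map $T$ from $\R^E$ to a Sobolev space is an \textit{extension operator of depth} at most $k$ if $(Tf)|_E=f$ and each functional $f\mapsto(Tf)(y)$, $y\in\R^d$, has depth at most $k$. By \cite{FIL14b}, norm and depth cannot both be bounded independently of $E$, even in $L^{2,p}(\R^2)$.

\begin{cor}
Let $m,d\ge1$ and $d<p<\infty$, and let $k$ be as in Theorem \ref{th:main}.
\begin{enumerate}[label=\roman*.]
\item Arbitrary sets: Let $E\subset\R^d$ be any set and $f:E\to\R$. Let $\Gamma(f)$ be the supremum of $(\sum_l|\xi_l(f)|^p)^{1/p}$ over all finite families of functionals of depth at most $k$ on $E$ that satisfy $\sum_l|\xi_l(F|_E)|^p\le\|F\|_{(1)}^p$ on $W^{m,p}(\R^d)$. Then $f$ extends to $W^{m,p}(\R^d)$ if and only if $\Gamma(f)<\infty$, and in this case $\|f\|_{E,1}\approx\Gamma(f)$.
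\item Random extension operators: For every finite $E$ there is a random extension operator $T$ of depth at most $C(m,d,p)$, taking finitely many values, such that $\mathbb E\,\|\nabla^mTf\|_p^p\lesssim|f|_E^p$ for all $f$.
\end{enumerate}
\end{cor}

\begin{proof}
\begin{enumerate}[label=\roman*.]
\item Every extension $F$ satisfies $\Gamma(f)\le\|F\|_{(1)}$. Conversely, let $\Gamma(f)<\infty$. By Theorem \ref{th:main}, the set $\{F:\|F\|_{(1)}\le C\Gamma(f),\ F|_S=f|_S\}$ is nonempty for each finite $S\subset E$. These sets are weakly compact and have the finite intersection property, so they have a common element.

\item We add the following to the conclusion of Proposition \ref{prop:induction}: there is a random extension operator of depth at most $C$, taking finitely many values, with $\mathbb E\|Tf\|_{(r)}^p\le C\|f\|_{E,r}^p$. For a single point, a scaled bump function provides such an operator. The partition of unity in Lemma \ref{lem:local} preserves the property, and so does passing to a comparable scale. In the induction step we therefore have such operators $T_Q$ for the sets $E_Q$.

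Choose $\mathbf R(f)$ as in Remark \ref{rem:random}, independently of the $T_Q$. Put $H_Q:=T_Q(f-R_{z(Q)}(f))$ and $Tf:=\chi F_0$ as in the proof of Lemma \ref{lem:latent}. Taking expectations in \eqref{eq:patch}, first with $\mathbf R(f)$ fixed, gives
\[
\mathbb E\|Tf\|^p_{(1)}\lesssim\mathbb E\,\Phi(f,\mathbf R(f))\lesssim\|f\|_{E,1}^p.
\]
Each value of $Tf$ involves boundedly many cubes, and each $R_z(f)$ involves at most $Dk_{w+1}$ data values. So the depth stays bounded, and the induction closes.

For the seminorm, take $r=\diam E$ and use $f\mapsto R(f)+T(f-R(f))$. Here $R(f)\in\Pol$ is obtained, independently of $T$, by applying Remark \ref{rem:random} to the last step of the proof of Theorem \ref{th:main}, with a fixed linear lift from the quotient space to $\Pol$.\qedhere
\end{enumerate}
\end{proof}

The finiteness principle for $C^m$ is usually stated in terms of trace norms on small subsets. The last theorem shows that this form has no weighted Sobolev analogue, even if the subsets may contain $o(N)$ points and their number is not restricted.

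\begin{theorem}\label{th:counter}
Let $m=2$ and $2\le d<p<\infty$. For every $n\ge3$ there is a set $E\subset\R^d$ of $n+2$ points with the following property. If weights $\lambda_S\ge0$ satisfy
\begin{equation}\label{eq:subsets}
|g|_E^p\le\sum_{S\subset E,\ \#S\le k}\lambda_S\,|g|_S^p\le b\,|g|_E^p\qquad\text{for all }g\in\R^E,
\end{equation}
then $b\ge c\,n/k$, where $c=c(d,p)>0$.
\end{theorem}

\begin{proof}
Let $h:=1/n$, and let $0<\varepsilon\le h$ be sufficiently small in terms of $n,d,p$. In the plane of the first two coordinates, let $E$ consist of
\[
x_i:=(ih,(-1)^i\varepsilon)\quad(1\le i\le n),\qquad z:=(2,0),\qquad z':=(2,\varepsilon^2).
\]
If $F(z)=F(z')$, then $\partial_2F$ vanishes between these points. By \eqref{eq:morrey} we then have $|\partial_2F|\lesssim\|\nabla^2F\|_p$ on $B(0,3)$, and so
\begin{equation}\label{eq:flatten}
|F(x_i)-F(ih,0)|\lesssim\varepsilon\|\nabla^2F\|_p .
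\end{equation}
Call a set $S$ in \eqref{eq:subsets} \textit{full} if it contains $z$, $z'$ and at least two of the $x_i$. We test \eqref{eq:subsets} with two functions.
\begin{enumerate}[label=\roman*.]
\item Let $g(y):=y_1^2$, so that $|g|_E\lesssim1$. Let $S$ be full with $x_i,x_j\in S$ and $i<j$, and let $F$ extend $g$ from $S$. By \eqref{eq:flatten}, the mean slopes of $F(\cdot,0)$ on $[ih,jh]$ and $[jh,2]$ are $ih+jh$ and $2+jh$, up to errors $O(\|\nabla^2F\|_p)$. Both slopes are values of $\partial_1F$ in $B(0,3)$, so they differ by $O(\|\nabla^2F\|_p)$. Since $2-ih\ge1$, we get $|g|_S\gtrsim1$. Hence
\[
\sum_{S\text{ full}}\lambda_S\lesssim b .
\]

\item Let $f(x_i):=(-1)^i$ and $f(z):=f(z'):=0$, and let $F$ extend $f$. By \eqref{eq:flatten}, either $\|\nabla^2F\|_p\gtrsim1/\varepsilon$, or all second differences of the sequence $F(ih,0)$ have modulus at least $2$. In the second case \eqref{eq:morrey} gives $\int_{B((ih,0),2h)}|\nabla^2F|^p\gtrsim h^{d-2p}$ for $1<i<n$. For small $\varepsilon$, both cases yield
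\[
|f|_E^p\gtrsim n\,h^{d-2p}.
\]
On the other hand, disjoint bump functions give $|f|_S^p\lesssim k\,h^{d-2p}$ whenever $\#S\le k$.

If $S$ is not full, then $|f|_S\lesssim\varepsilon$. Indeed, if $S$ contains at most one $x_i$, it is affinely independent and $|f|_S=0$. Otherwise it misses $z$ or $z'$. The affine function $y_2/\varepsilon$ agrees with $f$ except for an error $\varepsilon$ at $z'$, and if $z\notin S$ this error is removed by a bump of radius $1/2$.

Finally, $\lambda_S\le b$ whenever $|f|_S>0$. To see this, apply \eqref{eq:subsets} to the restrictions to $E$ of almost optimal extensions of $f|_S$.
\end{enumerate}
Inserting these bounds into the left inequality of \eqref{eq:subsets} for $f$ gives
\[
n\,h^{d-2p}\lesssim b\,k\,h^{d-2p}+2^{n+2}\,b\,\varepsilon^p .
\]
For $2^{n+2}\varepsilon^p\le1$ this proves the claim.
\end{proof}

\section{Conclusion and Outlook}

For $p>d$, the Sobolev trace norm on any finite set is equivalent to the $\ell^p$ norm of linearly many functionals of bounded depth. The assists are removed by a stabilized greedy selection: the restriction keeps each subsystem well conditioned, and the second criterion keeps any equation from being overused. Theorem \ref{th:counter} shows that trace norms on small subsets cannot take the place of the functionals.

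Several questions are not answered here. The depth in Theorem \ref{th:main} is far from optimal, as the case $m=d=2$ shows \cite{Shv14}. Our proof gives the existence of the functionals, and we have not shown that they can be computed in $O(N\log N)$ operations like the assisted ones of \cite{FIL16}. Finally, the argument needs pointwise derivatives of order $m-1$, so it does not cover $d/m<p\le d$. For $p=2$, a result in that range would give sparse matrices spectrally equivalent to inverse Sobolev kernel matrices on arbitrary point sets.

\end{document}
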